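\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\mL}{\mathrm L}
\newcommand{\mH}{\mathrm H}
\newcommand{\mW}{\mathrm W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

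\begin{document}

\title[Density functional theory in the thermodynamic limit]{v-representability and Hohenberg--Kohn theorem for three-dimensional Coulomb crystals in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Density functional theory, v-representability, Hohenberg--Kohn theorem, thermodynamic limit, Kohn--Sham potential, Bogoliubov inequality}

\begin{abstract}
We study the density-to-potential problem for infinite three-dimensional crystals of electrons with Coulomb interaction, at zero or positive temperature. We prove that every strictly positive periodic density in $\mW^{1,\infty}\cap\mH^2$ is an equilibrium density, in the thermodynamic limit, for a periodic potential in Lieb's class $\mL^{3/2}$, and that this potential is unique up to a constant. In particular, the universal functional per unit cell is differentiable at these densities and the exchange-correlation potential of a solid exists. For non-interacting electrons at zero temperature, every such density is the density of a filled Fermi sea, so that the Kohn--Sham ansatz holds without fractional occupations. The main ingredient is a bound on the potential that is independent of the volume and of the number of electrons. It follows from a Bogoliubov inequality and an endpoint Sobolev estimate.
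\end{abstract}
\maketitle

\section{Introduction}

Density functional theory (DFT) is the standard tool for computing the electronic structure of solids. It rests on two statements about the relation between potentials and densities. The first is the Hohenberg--Kohn theorem \cite{HK64}, extended to positive temperature by Mermin \cite{Mer65}: the equilibrium density determines the external potential. The second is $v$-representability: every reasonable density comes from some potential, both with and without interaction. The latter is what gives a meaning to the Kohn--Sham equations \cite{KS65} and to the exchange-correlation potential.

The rigorous results on these statements concern finitely many particles. Uniqueness is usually derived from unique continuation for the many-body wave-function \cite{Lie83,Gar18}. Existence is known on lattices \cite{CCR85} and in one dimension \cite{SPR+24,Cor25b,SPR+26}. In higher dimensions it is described as largely open in \cite[Remark 2.25]{LLO26}, and a recent preprint constructs a molecule in $\R^3$ whose density has no Kohn--Sham potential in $\mL^{3/2}+\mL^\infty$ \cite{OAI26}. For infinite gases, the energy at prescribed density has been studied in \cite{LLS20,CL26}, and periodic Kohn--Sham potentials can be approximated by regularization \cite{BHF+26}. However, we know of no existence or uniqueness theorem for the potential of an infinite interacting system in the continuum.

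Our starting point is the work of Carvalho Corso \cite{Cor25a}. Building on \cite{SPR+24}, it shows that on the one-dimensional torus the non-interacting ensemble ground-state densities of potentials in $\mH^{-1}$ are exactly the functions satisfying
\begin{align*}
\sqrt\rho\in\mH^1,\qquad \int\rho=N,\qquad \rho>0,
\end{align*}
and that each of them determines its potential. A torus is the model of a crystal, but a crystal is three-dimensional, its electrons interact through the Coulomb force, and their number grows with the volume. This leads to two questions.
\begin{enumerate}[label=(\arabic*)]
\item Does the density of an infinite Coulomb crystal determine its potential? Unique continuation in a fixed volume does not decide this, because two different densities can have the same limit.
\item Is every positive, sufficiently regular, periodic density produced by a potential in the infinite crystal? The duality argument of \cite{SPR+24} does not decide this. In three dimensions it yields a distribution that is too singular to define a Hamiltonian, and it would have to be controlled as the volume grows.
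\end{enumerate}

We answer the second question affirmatively, and the first one for positive Lipschitz densities as well as for the potentials of point nuclei. More precisely, our contributions are the following.
\begin{enumerate}[label=(\roman*)]
\item For every strictly positive periodic density in $\mW^{1,\infty}\cap\mH^2$ we construct a representing potential in each supercell, and we bound it in $\mL^{3/2}$ \emph{independently of the supercell}. The temperature and the strength of the Coulomb repulsion are arbitrary.
\item We prove a Hohenberg--Kohn theorem in the thermodynamic limit. It needs no spectral gap and no unique continuation, and it does not exclude phase transitions.
\item We deduce that every density as in (i) is represented in the infinite crystal by a unique potential, which is minus the derivative of the universal functional per cell.
\item We show that every such density is the density of the filled Fermi sea of a unique periodic Schr\"odinger operator. This is the Kohn--Sham ansatz in its original form, which is known to fail for some densities of finite systems \cite{Lev82,Lie83}.
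\end{enumerate}

\section{Main results}

\subsection{Notation}
Let $\T=\R^3/\Z^3$ be the unit cell. We identify functions on $\T$ with periodic functions on $\R^3$, and integrals and norms without a stated domain are taken over $\T$. We fix the number $\nu\in\N$ of electrons per cell, the number $q\in\N$ of spin states, a coupling constant $\lambda\ge0$ and a temperature $\theta\geq0$. Constants may depend on these four parameters, but never on the size of the supercell.

For $L\in\N$, the supercell is $\Lambda_L=\R^3/L\Z^3$ and contains $N=\nu L^3$ electrons. Its Coulomb kernel $G_L$ is the solution of $-\Delta G_L=4\pi(\delta_0-L^{-3})$ with zero mean. The space of potentials is
\begin{align*}
\cV\coloneqq\mL^{3/2}(\T;\R),\qquad\text{and we set}\qquad \cV_0\coloneqq\Big\{v\in\cV:\int v=0\Big\}.
\end{align*}
For $v\in\cV$ we define, as a form sum on $\bigwedge^N\mL^2(\Lambda_L;\C^q)$,
\begin{align*}
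H_L(v)=K+\lambda W+\sum_{j=1}^Nv(x_j),\qquad K=-\sum_{j=1}^N\Delta_{x_j},\qquad W=\sum_{j<k}G_L(x_j-x_k).
\end{align*}
A neutral crystal with nuclear charges $Z_a$ at the positions $R_a$ corresponds to $\lambda=1$, $\nu=\sum_aZ_a$ and $v=-\sum_aZ_aG_1(\cdot-R_a)$.

A \emph{state} is an operator $\Gamma\geq0$ with $\tr\Gamma=1$ and $\tr K\Gamma<\infty$. We write $\rho_\Gamma$ for its spin-summed one-particle density, averaged over the $L^3$ lattice translations. Thus $\rho_\Gamma$ is a function on $\T$ with integral $\nu$. With $S(\Gamma)=-\tr\Gamma\log\Gamma$, we set
\begin{align*}
\cF(\Gamma)\coloneqq\frac{\tr (K+\lambda W)\Gamma-\theta S(\Gamma)}{L^3},\qquad
F_L(\rho)\coloneqq\inf_{\rho_\Gamma=\rho}\cF(\Gamma),\qquad
e_L(v)\coloneqq\inf_\Gamma\Big\{\cF(\Gamma)+\int v\rho_\Gamma\Big\}.
\end{align*}
So $F_L$ is the Lieb functional per cell, with $\inf\emptyset=+\infty$, and $e_L$ is the free energy per cell. The minimizers for $e_L(v)$ are the \emph{equilibrium states} of $H_L(v)$: the mixed ground-states if $\theta=0$, and the Gibbs state if $\theta>0$. The average of an equilibrium state $\Gamma$ over the lattice translations is again an equilibrium state, and its actual one-particle density is $\rho_\Gamma$.

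Finally, we put $\norm Y_*\coloneqq\norm Y_\infty+\norm{\nabla Y}_\infty+\norm{\nabla^2Y}_2$ and
\begin{align*}
\cD\coloneqq\Big\{\rho\in\mW^{1,\infty}(\T)\cap\mH^2(\T):\ \rho>0,\ \int\rho=\nu\Big\},\qquad b(\rho)\coloneqq\norm\rho_*+\norm{1/\rho}_\infty .
\end{align*}
The class $\cD$ allows cusps of the form $\mathrm e^{-Z|x|}$, as produced by point nuclei.

\subsection{Main results}
All our existence results rest on the following theorem. Its point is the uniformity in $L$.

\begin{theorem}[Representability with volume-independent bounds]\label{thm:uniform}
Let $\rho\in\cD$. For every $L\in\N$ there is exactly one $v_L\in\cV_0$ such that $\rho=\rho_\Gamma$ for an equilibrium state $\Gamma$ of $H_L(v_L)$. Moreover,
\begin{align}
\norm{v_L}_{3/2}\le C,\label{eq:uniform}
\end{align}
where $C$ depends only on $\nu,q,\lambda,\theta$ and an upper bound for $b(\rho)$.
\end{theorem}

To pass to infinite systems we need the following notions.

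\begin{definition}[Equilibrium densities]\label{def:eq}
Let $(L_n)$ be a sequence in $\N$. We call $\rho$ an \emph{equilibrium density of $v\in\cV$} along $(L_n)$ if there are states $\Gamma_n$ on $\Lambda_{L_n}$ such that
\begin{align*}
\cF(\Gamma_n)+\int v\rho_{\Gamma_n}-e_{L_n}(v)\to0\qquad\text{and}\qquad\rho_{\Gamma_n}\to\rho\quad\text{in }\mL^1(\T).
\end{align*}
We call $(L_n)$ a \emph{thermodynamic sequence} if $L_n\to\infty$ and $e(v)\coloneqq\lim_ne_{L_n}(v)$ exists for all $v\in\cV$. In this case the \emph{universal functional per cell} is
\begin{align}
f(\rho)\coloneqq\sup_{v\in\cV}\Big\{e(v)-\int v\rho\Big\},\qquad\rho\in\mL^3(\T;\R).\label{eq:f}
\end{align}
\end{definition}

Every limit of densities of equilibrium states of $H_{L_n}(v)$ is an equilibrium density of $v$. A potential may have several of them, for instance at a phase transition.

\begin{remark}[Existence of the limit]\label{rem:limit}
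Every sequence $L_n\to\infty$ has a thermodynamic subsequence, by Lemma~\ref{lem:bounds}\ref{it:lip} below, the separability of $\cV$ and a diagonal argument. Our results hold along \emph{every} thermodynamic sequence. For $\lambda=\theta=0$ the limit does not depend on the sequence, see~\eqref{eq:bloch}. We neither prove nor use this in the other cases.
\end{remark}

The next theorem answers question (1).

\begin{theorem}[Hohenberg--Kohn theorem]\label{thm:HK}
Let $\rho$ be an equilibrium density of both $v\in\cV$ and $v'\in\cV$ along some sequence $(L_n)$. Suppose that
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} $\rho$ is Lipschitz continuous and strictly positive, or
\item\label{it:b} $v$ and $v'$ are real-analytic outside a finite subset of $\T$.
\end{enumerate}
Then $v-v'$ is constant.
\end{theorem}

Case \ref{it:b} covers all crystals of point nuclei and makes no assumption on the density. Combining the two theorems, we obtain the answer to question (2).

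\begin{theorem}[$v$-representability in the thermodynamic limit]\label{thm:infinite}
Fix a thermodynamic sequence $(L_n)$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:exist} Every $\rho\in\cD$ is an equilibrium density of exactly one potential $v[\rho]\in\cV_0$. The potentials $v_{L_n}$ of Theorem~\ref{thm:uniform} converge weakly to $v[\rho]$ in $\mL^{3/2}(\T)$, and $F_{L_n}(\rho)\to f(\rho)$.
\item\label{it:diff} If $\rho_j\to\rho$ uniformly, with $\rho_j,\rho\in\cD$ and $\sup_jb(\rho_j)<\infty$, then $v[\rho_j]\rightharpoonup v[\rho]$ in $\mL^{3/2}(\T)$. Moreover, for $\rho\in\cD$ and every real $\sigma\in\mW^{1,\infty}\cap\mH^2$ with zero mean,
\begin{align*}
\fr\mathrm{ac{\mathrm d}{\mathrm dt}}f(\rho+t\sigma)\Big|_{t=0}=-\int v[\rho]\,\sigma .
\end{align*}
\item\label{it:var} For every $v\in\cV$ we have $e(v)=\inf_{\rho\in\cD}\{f(\rho)+\int v\rho\}$.
\end{enumerate}
\end{theorem}

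By \ref{it:var}, the exact free energy of any crystal is obtained by minimizing over densities that are representable both with and without interaction. In the non-interacting case the representation takes an explicit form.

\begin{theorem}[Kohn--Sham representation of a crystal]\label{thm:KS}
For every $\rho\in\cD$ there is exactly one $v^{\rm KS}[\rho]\in\cV_0$ such that, for some $\mu\in\R$,
\begin{align}
\rho(x)=q\,\mathbf 1_{(-\infty,\mu]}\big(-\Delta+v^{\rm KS}[\rho]\big)(x,x),\label{eq:KS}
\end{align}
where the operator acts on $\mL^2(\R^3)$. It is the potential $v[\rho]$ of Theorem~\ref{thm:infinite} for $\lambda=\theta=0$.
\end{theorem}

\begin{remark}[The exchange-correlation potential]
Let $\theta=0$, and let $E_{\rm Hxc}$ be the difference of the functionals $f$ for $\lambda=1$ and $\lambda=0$. By Theorem~\ref{thm:infinite}\ref{it:diff}, $E_{\rm Hxc}$ has a G\^ateaux derivative $v_{\rm Hxc}[\rho]\in\cV_0$ at every $\rho\in\cD$. If $\rho\in\cD$ is a ground-state density of the interacting crystal with potential $v\in\cV_0$, then \eqref{eq:KS} holds with $v^{\rm KS}[\rho]=v+v_{\rm Hxc}[\rho]$. These are the exact Kohn--Sham equations, for metals and insulators alike.
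\end{remark}

\subsection{Outline of the paper}
The proof of Theorem~\ref{thm:uniform} is given in Section~\ref{sec:uniform}. For smooth $\rho$, the Hahn--Banach theorem provides a Lagrange multiplier $v$ that is only a distribution. We test its optimality against two motions of the electrons in a coordinate direction: a rigid translation and a periodic displacement of amplitude $Y/\rho$. The second variation of the free energy is a positive semidefinite $2\times2$ matrix. Writing $m(Y)=\inner{v,\partial_k^2Y}$, the sign of its determinant gives
\begin{align*}
m(Y)^2\le m(\rho)\big(m(Y^2/\rho)+C\norm Y_*^2\big).
\end{align*}
The many-body problem enters only through the constant $C$, which is controlled by the energy per cell. Since $\norm\cdot_*$ is an algebra norm, this inequality can be closed to give $|m(Y)|\le C\norm Y_*$. An endpoint Sobolev inequality then yields $v\in\mL^{3/2}$.

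Theorem~\ref{thm:HK} uses only the first variation and is proved in Section~\ref{sec:HK}. Theorems~\ref{thm:infinite} and~\ref{thm:KS} are proved in Section~\ref{sec:infinite}. Section~\ref{sec:background} collects the tools, and Section~\ref{sec:conclusion} lists what remains open.

Several of the ingredients are classical. The first variation is the force-balance equation, whose role in DFT is discussed in \cite{TPT+19}. The determinant inequality is a Bogoliubov inequality, of the kind used for crystals by Mermin \cite{Mer68}. Obtaining regularity from convex duality and translations is a known device in the calculus of variations \cite{San18}. The smearing of charges goes back to Onsager (see \cite{LN75}), and variations of the Coulomb energy under transport are central in \cite{LS18}. The endpoint estimate rests on work of Bourgain--Brezis \cite{BB07} and Van Schaftingen \cite{VS08,VS13}, and Theorem~\ref{thm:KS} uses a theorem of Shen \cite{She01}.

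\section{Mathematical background}\label{sec:background}

\subsection{An algebra of test functions}
Fix an even function $0\le\varphi\in C_c^\infty(\R^3)$ with integral one and support in the unit ball, and let $\varphi_r=r^{-3}\varphi(\cdot/r)$. For $\delta\ge0$ and $Y\in C^\infty(\T)$ we set $\norm Y_{(\delta)}\coloneqq\norm Y_*+\delta\norm Y_{C^3}$. The Leibniz rule, the Gagliardo--Nirenberg inequality $\norm{\nabla Y}_4^2\lesssim\norm Y_\infty\norm{\nabla^2Y}_2$ and interpolation between $C^0$ and $C^3$ give
\begin{align}
\norm{YZ}_{(\delta)}\lesssim\norm Y_\infty\norm Z_{(\delta)}+\norm Z_\infty\norm Y_{(\delta)},\label{eq:algebra}
\end{align}
with a constant independent of $\delta$. By Young's inequality and the mean value theorem,
\begin{align}
\norm{Y*\varphi_r}_{(\delta)}\le\norm Y_{(\delta)},\qquad
\norm{\partial_k(Y*\varphi_r)}_*\lesssim r^{-1}\norm Y_*,\qquad
\norm{Y-Y*\varphi_r}_\infty\le r\norm Y_*.\label{eq:mollify}
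\end{align}
For $\rho\in\cD$, the chain rule bounds $\norm{1/\rho}_*$ in terms of $b(\rho)$. We also have $\rho*\varphi_r\in\cD$ and $b(\rho*\varphi_r)\le b(\rho)$.

\subsection{Energy bounds}
Let $0\le\eta\in C_c^\infty(\R^3)$ be radial, with integral one and support in $\{|x|<1/2\}$. By Newton's theorem,
\begin{align*}
w\coloneqq|\cdot|^{-1}-\eta*\eta*|\cdot|^{-1}
\end{align*}
is non-negative and supported in the unit ball, and $w-|\cdot|^{-1}$ is smooth. Let $w_L$ and $\eta_L$ be the $L\Z^3$-periodizations of $w$ and $\eta$. Then
\begin{align*}
G_L=\eta*\eta*G_L+w_L-L^{-3}\int_{\R^3}w,
\end{align*}
since both sides have the same Laplacian and zero mean. It follows that
\begin{align}
W=W_{\rm s}+W_{\ell}-c_LN,\qquad
W_{\rm s}\coloneqq\sum_{j<k}w_L(x_j-x_k),\qquad
W_\ell\coloneqq\frac1{8\pi}\int_{\Lambda_L}\Big|\nabla G_L*\sum_j\eta_L(\cdot-x_j)\Big|^2.\label{eq:split}
\end{align}
Here $W_{\rm s},W_\ell\ge0$, and $2c_L=(\eta*\eta*G_L)(0)+(N-1)L^{-3}\int_{\R^3}w$. The constants $c_L$ are bounded because $G_L(x)=L^{-1}G_1(x/L)$. We measure the size of a state by
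\begin{align*}
\cE(\Gamma)\coloneqq L^{-3}\tr\big(K+\lambda W_{\rm s}+\lambda W_\ell\big)\Gamma .
\end{align*}

The short-range energy controls the number of close pairs. For $1\le j,k\le N$ and $n\in\Z^3$, write $z_{jkn}=x_j-x_k+Ln$. Then
\begin{align}
\#\{(j,k,n):|z_{jkn}|\le2\}+\sum_{j\ne k,\ |z_{jkn}|\le2}|z_{jkn}|^{-1}\lesssim N+W_{\rm s}.\label{eq:pairs}
\end{align}
Indeed, divide $\Lambda_L$ into cubes of a fixed side length, so small that $w(x-y)\geq1$ whenever $x,y$ lie in the same cube. If the cube $c$ contains $N_c$ electrons, the first term is at most $C\sum_cN_c^2\le C(N+2W_{\rm s})$. For the second term use $|z|^{-1}\le w(z)+C$.

\begin{lemma}[Basic properties of the functionals]\label{lem:bounds}
The following hold, with constants independent of $L$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:coercive} Every state satisfies $\cF(\Gamma)\ge\frac12\cE(\Gamma)-C$ and $\norm{\rho_\Gamma}_3+\norm{\nabla\rho_\Gamma}_1\le C(1+\cE(\Gamma))$.
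\item\label{it:upper} If $\rho\ge0$ is bounded, $\sqrt\rho\in\mH^1(\T)$ and $\int\rho=\nu$, then $F_L(\rho)\le\norm{\nabla\sqrt\rho}_2^2+C$, where $C$ depends on $\rho$ only through an upper bound for $\norm\rho_\infty$.
\item\label{it:convex} $F_L$ is convex and lower semicontinuous on $\mL^1(\T)$, its infimum is attained whenever it is finite, and $F_L(\rho*\varphi_r)\le F_L(\rho)$.
\item\label{it:lip} Every $v_0\in\cV$ has a neighborhood on which the functions $e_L$ are uniformly bounded and uniformly Lipschitz. For $v$ in this neighborhood, all states with $\cF(\Gamma)+\int v\rho_\Gamma\le e_L(v)+1$ satisfy $\cE(\Gamma)\le C(v_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:coercive} If $\theta>0$, the Gibbs variational principle for free fermions on Fock space gives
\begin{align*}
\theta S(\Gamma)\le\tfrac12\tr K\Gamma+\theta q\sum_{p\in(2\pi/L)\Z^3}\log\big(1+\mathrm e^{-|p|^2/(2\theta)}\big)\le\tfrac12\tr K\Gamma+CL^3 .
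\end{align*}
Together with \eqref{eq:split}, this proves the first bound. The Hoffmann-Ostenhof inequality \cite{HH77} and the convexity of $\rho\mapsto\norm{\nabla\sqrt\rho}_2^2$ give $\norm{\nabla\sqrt{\rho_\Gamma}}_2^2\le\cE(\Gamma)$. The second bound follows by the Sobolev and Cauchy--Schwarz inequalities.

\ref{it:upper} Let $a=\norm\rho_\infty$. Choose $R$, depending only on an upper bound for $a$, such that the ball $\{|p|\le R\}$ contains at least $aL^3$ points of $(2\pi/L)\Z^3$ for every $L$. Then a multiple $0\le g\le1$ of the projection $\mathbf 1(-\Delta\le R^2)$ on $\mL^2(\Lambda_L;\C^q)$ has the constant density $a$. The operator $\gamma=\sqrt{\rho/a}\,g\sqrt{\rho/a}$ satisfies $0\le\gamma\le1$, has density $\rho$, and
\begin{align*}
\tr(-\Delta\gamma)\le L^3\norm{\nabla\sqrt\rho}_2^2+R^2N.
\end{align*}
By Lieb's variational principle \cite{Lie81}, $\gamma$ is the one-particle density matrix of an $N$-particle state $\Gamma$ in which the expectation of $\sum_{j<k}U(x_j-x_k)$ is at most $\frac12\iint_{\Lambda_L^2} U(x-y)\rho(x)\rho(y)$ for every $U\geq0$. We take $U=G_L+C_0/L$ with $C_0=-\inf G_1$ and obtain
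\begin{align*}
\tr W\Gamma\le\frac12\iint_{\Lambda_L^2}G_L(x-y)\rho(x)\rho(y)\dd x\dd y+\frac{C_0N}{2L}\lesssim L^3(1+\norm\rho_2^2).
\end{align*}
In the last step we used that $\rho$ has only frequencies in $2\pi\Z^3$. Since $S(\Gamma)\ge0$, the claim follows.

\ref{it:convex} The functional $\cF$ is convex and invariant under all translations of $\Lambda_L$. This gives the convexity of $F_L$. Averaging the translates of a state with the weight $\varphi_r$ gives the last assertion. Since $K$ has compact resolvent, the sets $\{\Gamma:\tr K\Gamma\le C\}$ are compact in the trace norm. In this norm, $\Gamma\mapsto\rho_\Gamma\in\mL^1$ is continuous and $\cF$ is lower semicontinuous. For $\theta=0$ the latter is Fatou's lemma. For $\theta>0$ it holds because $L^3\cF/\theta$ is, up to a constant, the relative entropy with respect to the Gibbs state of $H_L(0)$. In view of \ref{it:coercive}, the remaining assertions follow.

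\ref{it:lip} Write $v_0$ as a bounded function plus a function of small $\mL^{3/2}$ norm. By \ref{it:coercive}, $|\int v\rho_\Gamma|\le\frac14\cE(\Gamma)+C(v_0)$ for all $v$ near $v_0$. By \ref{it:upper} with $\rho=\nu$, also $e_L(v)\le C(v_0)$. Hence $e_L(v)$ is bounded, and so are $\cE(\Gamma)$ and $\norm{\rho_\Gamma}_3$ for all almost minimizers. Using these as trial states for a second potential gives the Lipschitz bound.
\end{proof}

\subsection{Deformations of a state}
Let $\mathcal B$ be the set of vector fields $X\in C^\infty(\T;\R^3)$ with $\norm X_\infty+\norm{\nabla X}_\infty<1/2$. For $X\in\mathcal B$, the map $\Phi(x)=x+X(x)$ is a diffeomorphism of $\T$ and of every $\Lambda_L$. With $J=\det D\Phi$, the formula
\begin{align*}
(U_X\psi)(\Phi(x))=J(x)^{-1/2}\psi(x)
\end{align*}
defines a unitary operator on $\mL^2(\Lambda_L;\C^q)$. We let $\Gamma_X$ be the conjugate of $\Gamma$ by $U_X^{\otimes N}$. If $\rho=\rho_\Gamma$, then the density of $\Gamma_X$ is the push-forward $\rho_X=(\rho/J)\circ\Phi^{-1}$. Thus
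\begin{align}
\int u\,\rho_X=\int u\big(x+X(x)\big)\rho(x)\dd x,\qquad u\in\cV.\label{eq:push}
\end{align}

\begin{lemma}[Cost of a deformation]\label{lem:deform}
Let $\Gamma$ be a state. The function $X\mapsto\cF(\Gamma_X)$ is of class $C^2$ on the intersection of $\mathcal B$ with any finite-dimensional space of smooth fields. It does not change when a constant vector is added to $X$. Moreover, for $X\in C^\infty(\T;\R^3)$ and $m=1,2$,
\begin{align}
\Big|\frac{\mathrm d^m}{\mathrm dt^m}\cF(\Gamma_{tX})\Big|&\le C(X)\,\big(1+\cE(\Gamma)\big)&&\text{whenever }tX\in\mathcal B,\label{eq:rough}\\
\Big|\frac{\mathrm d^m}{\mathrm dt^m}\cF(\Gamma_{tX})\Big|_{t=0}\Big|&\le C\big(b(\rho_\Gamma)\big)\big(1+\cE(\Gamma)\big)\norm X_*^m&&\text{if }\rho_\Gamma\in\cD.\label{eq:fine}
\end{align}
The constants do not depend on $L$.
\end{lemma}

\begin{proof}
Adding a constant to $X$ translates $\Gamma_X$, which does not change $\cF$. The entropy of $\Gamma_X$ does not depend on $X$. We treat the three remaining contributions in turn.

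\emph{Kinetic energy.} Let $\phi_\alpha$ and $n_\alpha$ be the natural orbitals and occupation numbers of $\Gamma$. Let $\tau_{ij}$ be the average over lattice translations of $\sum_\alpha n_\alpha\operatorname{Re}\inner{\partial_i\phi_\alpha,\partial_j\phi_\alpha}_{\C^q}$, so that $\norm{\tau_{ij}}_1\le\cE(\Gamma)$. With $A=(D\Phi)^{-1}(D\Phi)^{-T}$ and $\rho=\rho_\Gamma$, a change of variables gives
\begin{align*}
L^{-3}\tr K\Gamma_X=\int\Big(\sum_{i,j}A_{ij}\tau_{ij}-\frac12\nabla\rho\cdot A\nabla\log J+\frac14\rho\,\nabla\log J\cdot A\nabla\log J\Big).
\end{align*}
This expression is smooth in $X$, and it satisfies \eqref{eq:rough} by Lemma~\ref{lem:bounds}\ref{it:coercive}. Now replace $X$ by $tX$. At $t=0$ we have $A=1$, $\nabla\log J=0$, and pointwise
\begin{align*}
|\partial_t^mA|\lesssim|\nabla X|^m,\qquad|\partial_t^m\nabla\log J|\lesssim|\nabla X|^{m-1}|\nabla^2X|.
\end{align*}
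Hence the $m$-th derivative at $t=0$ is bounded by $C(\cE(\Gamma)+\norm{\nabla\rho}_2+\norm\rho_\infty)\norm X_*^m$.

For the interaction, $\tr W\Gamma_Y$ is the expectation in $\Gamma$ of $W$ evaluated at the points $x_j+Y(x_j)$. We claim that, for $Y\in\mathcal B$ and distinct $x_j$, the $m$-th derivative of this function with respect to $Y$, in the direction $X$, is bounded by
\begin{align}
C\big(\norm X_\infty+\norm{\nabla X}_\infty\big)^m\big(N+W_{\rm s}+W_\ell\big),\label{eq:claim}
\end{align}
where $W_{\rm s}$ and $W_\ell$ are evaluated at the undisplaced points. The lemma then follows by dominated convergence.

\emph{Short-range energy.} The vector $z=z_{jkn}$ is replaced by $z+Y(x_j)-Y(x_k)$, which has length at least $|z|/2$. By periodicity, $|X(x_j)-X(x_k)|\le\norm{\nabla X}_\infty|z|$. Since $|\nabla^mw(y)|\lesssim|y|^{-1-m}\mathbf 1(|y|\le1)$, the $m$-th derivative of the corresponding term is at most $C\norm{\nabla X}_\infty^m|z|^{-1}\mathbf 1(|z|\le2)$. We sum over the pairs and use \eqref{eq:pairs}.

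\emph{Long-range energy.} Let $E_Y=\nabla G_L*\sum_j\eta_L(\cdot-x_j-Y(x_j))$. Its $m$-th derivative in the direction $X$ is $-\nabla G_L*\dv P_m$, where
\begin{align*}
P_m=\sum_jX(x_j)\,\big(-X(x_j)\cdot\nabla\big)^{m-1}\eta_L\big(\cdot-x_j-Y(x_j)\big).
\end{align*}
We have $|P_m(x)|\lesssim\norm X_\infty^m\,\#\{(j,n):|x_j+Ln-x|\le1\}$. So \eqref{eq:pairs} gives
\begin{align*}
\norm{P_m}_{\mL^2(\Lambda_L)}\lesssim\norm X_\infty^m(N+W_{\rm s})^{1/2}.
\end{align*}
The operator $\nabla G_L*\dv$ is a Fourier multiplier of norm $4\pi$ on $\mL^2(\Lambda_L)$. Therefore the derivatives of $E_Y$ satisfy the same bound. Integrating the first derivative from $0$ to $Y$, we also find $\norm{E_Y}_{\mL^2(\Lambda_L)}^2\lesssim N+W_{\rm s}+W_\ell$. The product rule for $\norm{E_Y}^2_{\mL^2(\Lambda_L)}$ now proves \eqref{eq:claim}.
\end{proof}

\subsection{An endpoint Sobolev inequality}
For a distribution $g$ on $\R^3$ and $m\in\N$, let
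\begin{align*}
\norm g_{\dot\mW^{-m,3/2}}\coloneqq\sup\big\{|\inner{g,Y}|:Y\in C_c^\infty(\R^3),\ \norm{\nabla^mY}_{\mL^3(\R^3)}\le1\big\}.
\end{align*}
We quote the following result. It is the case $n=k=3$ of \cite[Theorem 9.2]{VS13} for the cocanceling operator $(g_\alpha)\mapsto\sum_\alpha\partial^\alpha g_\alpha$; see also \cite{BB07,VS08}.

\begin{lemma}[Bourgain--Brezis, Van Schaftingen]\label{lem:VS}
Let $g_\alpha\in\mL^1(\R^3)$ be given for all multi-indices with $|\alpha|=3$. Then
\begin{align*}
\sum_{\alpha}\norm{g_\alpha}_{\dot\mW^{-1,3/2}}\lesssim\sum_{\alpha}\norm{g_\alpha}_{\mL^1(\R^3)}+\Big\lVert\sum_{\alpha}\partial^\alpha g_\alpha\Big\rVert_{\dot\mW^{-4,3/2}}.
\end{align*}
\end{lemma}

The consequence that we need would be immediate if $\mW^{2,3}$ were contained in $\mW^{1,\infty}$. Lemma~\ref{lem:VS} makes up for the failure of this embedding.

\begin{lemma}[Criterion for $\mL^{3/2}$]\label{lem:endpoint}
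Let $v$ be a real distribution on $\T$ with $\inner{v,1}=0$. Suppose that
\begin{align}
|\inner{v,\partial_k^2Y}|\le M\norm Y_*\qquad\text{for all }Y\in C^\infty(\T)\text{ and }k=1,2,3.\label{eq:hyp}
\end{align}
Then $v\in\mL^{3/2}(\T)$ and $\norm v_{3/2}\lesssim M$.
\end{lemma}

\begin{proof}
Given $\phi\in C^\infty(\T)$, let $Y$ be the solution of $\Delta Y=\phi-\int\phi$ with zero mean. Then $\norm Y_*\lesssim\norm Y_{\mW^{3,3}}\lesssim\norm\phi_{\mW^{1,3}}$, and hence
\begin{align}
|\inner{v,\phi}|\lesssim M\norm\phi_{\mW^{1,3}}.\label{eq:weak}
\end{align}
We now regard $v$ as a periodic distribution on $\R^3$ and put $u=\chi v$, where $\chi\in C_c^\infty(\R^3)$ equals one near $[0,1]^3$. For $Y\in C_c^\infty(\R^3)$ and $\tilde Y=Y-Y(0)$, we have
\begin{align*}
\chi\,\partial_k^2Y=\partial_k^2(\chi\tilde Y)-2\partial_k\chi\,\partial_k\tilde Y-\tilde Y\partial_k^2\chi .
\end{align*}
After periodization, we apply \eqref{eq:hyp} to the first term and \eqref{eq:weak} to the other two. This gives
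\begin{align*}
|\inner{\partial_k^2u,Y}|\lesssim M\big(\norm{\nabla Y}_{\mL^\infty(\R^3)}+\norm{\nabla^2Y}_{\mL^3(\R^3)}\big).
\end{align*}
Apply the Hahn--Banach theorem to the pairs $(\nabla Y,\nabla^2Y)\in C_0\times\mL^3$. We obtain finite measures $\sigma_{kj}$ and functions $g_{kij}\in\mL^{3/2}(\R^3)$, all of norm at most $CM$, such that
\begin{align}
\partial_k^2u=\sum_j\partial_j\sigma_{kj}+\sum_{i,j}\partial_i\partial_jg_{kij},\qquad k=1,2,3.\label{eq:decomp}
\end{align}
It suffices to bound $u*\varphi_r$ in $\mL^{3/2}(\R^3)$ uniformly in $r$. Convolving \eqref{eq:decomp} with $\varphi_r$, we may therefore assume that $u\in C_c^\infty(\R^3)$ and $\sigma_{kj}\in\mL^1(\R^3)$.

Let $k\ne l$. Since $\partial_l^2\partial_k^2u=\partial_k^2\partial_l^2u$, equation \eqref{eq:decomp} implies
\begin{align*}
\Big\lVert\sum_{j=1}^3\big(\partial_l^2\partial_j\sigma_{kj}-\partial_k^2\partial_j\sigma_{lj}\big)\Big\rVert_{\dot\mW^{-4,3/2}}\lesssim M.
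\end{align*}
The six operators $\partial_l^2\partial_j$ and $\partial_k^2\partial_j$, $j=1,2,3$, correspond to six \emph{different} multi-indices. Lemma~\ref{lem:VS} therefore gives $\norm{\sigma_{kj}}_{\dot\mW^{-1,3/2}}\lesssim M$ for all $k$ and $j$. Summing \eqref{eq:decomp} over $k$ and using the Calder\'on--Zygmund inequality, we get
\begin{align*}
\Big|\int_{\R^3}u\,\Delta Y\Big|\lesssim M\norm{\nabla^2Y}_{\mL^3(\R^3)}\lesssim M\norm{\Delta Y}_{\mL^3(\R^3)},\qquad Y\in C_c^\infty(\R^3).
\end{align*}
The functions $\Delta Y$ are dense in $\mL^3(\R^3)$, so $\norm u_{\mL^{3/2}(\R^3)}\lesssim M$.
\end{proof}

\section{The Hohenberg--Kohn theorem in the thermodynamic limit}\label{sec:HK}

\begin{proof}[Proof of Theorem~\ref{thm:HK}]
Let $\Gamma_n$ and $\Gamma_n'$ be the states of Definition~\ref{def:eq} for $v$ and $v'$, and let $\rho_n$ and $\rho_n'$ be their densities. By Lemma~\ref{lem:bounds}, the energies $\cE(\Gamma_n)$ and $\cE(\Gamma_n')$ are bounded, and the densities are bounded in $\mL^3$. Hence both densities converge to $\rho$ weakly in $\mL^3$.

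We begin as in the usual Hohenberg--Kohn argument. The two quantities
\begin{align*}
\cF(\Gamma_n)+\int v'\rho_n-e_{L_n}(v')\qquad\text{and}\qquad\cF(\Gamma_n')+\int v\rho_n'-e_{L_n}(v)
\end{align*}
are non-negative, and their sum is $\int(v'-v)(\rho_n-\rho_n')+o(1)=o(1)$. So the states $\Gamma_n$ are almost minimizers for both potentials.

Fix $X\in C^\infty(\T;\R^3)$. By \eqref{eq:rough} there is a bounded sequence $(s_n)$ such that
\begin{align*}
\cF\big((\Gamma_n)_{tX}\big)\le\cF(\Gamma_n)+s_nt+Ct^2\qquad\text{whenever }tX\in\mathcal B,
\end{align*}
with $C$ independent of $n$. Passing to a subsequence, we may assume that $s_n\to s$. We use $(\Gamma_n)_{tX}$ as a trial state for $u\in\{v,v'\}$ and let $n\to\infty$. By \eqref{eq:push} and the weak convergence of $\rho_n$, this gives
\begin{align*}
0\le st+Ct^2+\int u\,(\rho_{tX}-\rho).
\end{align*}
Both signs of $t$ are allowed, and $s$ is the same for $v$ and $v'$. Consequently,
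\begin{align}
\frac{\mathrm d}{\mathrm dt}\int v\,\rho_{tX}\Big|_{t=0}=-s=\frac{\mathrm d}{\mathrm dt}\int v'\rho_{tX}\Big|_{t=0}\label{eq:force}
\end{align}
whenever both derivatives exist.

In case \ref{it:a}, the map $t\mapsto\rho_{tX}\in\mL^3$ is differentiable at $0$, with derivative $-\dv(\rho X)$. Thus
\begin{align*}
\int(v-v')\dv(\rho X)=0
\end{align*}
for all smooth $X$, and by density for all $X\in\mW^{1,3}$. Choosing $X=Y/\rho$ with an arbitrary smooth vector field $Y$ shows that $\nabla(v-v')=0$.

In case \ref{it:b}, let $\Sigma$ be the finite exceptional set and take $X\in C_c^\infty(\T\setminus\Sigma;\R^3)$. By \eqref{eq:push} the derivatives in \eqref{eq:force} exist, and we obtain $\int\rho\,X\cdot\nabla(v-v')=0$. Hence $\nabla(v-v')$ vanishes almost everywhere on $\{\rho>0\}$, which has positive measure. As $\nabla(v-v')$ is real-analytic on the connected set $\T\setminus\Sigma$, it vanishes there identically.
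\end{proof}

\section{Representability with volume-independent bounds}\label{sec:uniform}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Uniqueness is Theorem~\ref{thm:HK}\ref{it:a} for the constant sequence $L_n=L$. We prove existence and the bound \eqref{eq:uniform} in four steps. In the first three we assume that $\rho$ is smooth. All constants $C$ depend only on the quantities listed in the theorem, and all test functions are real.

\emph{Step 1: a distributional potential.} By Lemma~\ref{lem:bounds}, $F_L$ is convex and bounded below on the affine space $\{\sigma\in C^1(\T):\int\sigma=\nu\}$, and it is bounded above in a neighborhood of $\rho$. By the Hahn--Banach theorem it has a subgradient at $\rho$. That is, there is a continuous linear functional $v$ on $C^1(\T)$, which we normalize by $\inner{v,1}=0$, such that
\begin{align}
F_L(\sigma)+\inner{v,\sigma}\ge F_L(\rho)+\inner{v,\rho}\qquad\text{for all }\sigma\in C^1(\T)\text{ with }\int\sigma=\nu.\label{eq:subgradient}
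\end{align}
Let $\Gamma$ be a minimizer for $F_L(\rho)$. Parts \ref{it:coercive} and \ref{it:upper} of Lemma~\ref{lem:bounds} give $\cE(\Gamma)\le C$.

\emph{Step 2: the Bogoliubov inequality.} Fix $k\in\{1,2,3\}$, let $\mathbf e_k$ be the $k$-th unit vector, and write
\begin{align*}
m(Y)\coloneqq\inner{v,\partial_k^2Y},\qquad Y\in C^\infty(\T).
\end{align*}
Given $Y$, consider for small $s$ and $t$ the field $X_{s,t}=(s+tY/\rho)\mathbf e_k$ and the function
\begin{align*}
\mathcal G(s,t)\coloneqq\cF(\Gamma_{X_{s,t}})+\inner{v,\rho_{X_{s,t}}}.
\end{align*}
By \eqref{eq:subgradient}, $\mathcal G$ has a minimum at the origin. The density $\rho_{X_{s,t}}(x)$ is a smooth function of $(s,t,x)$, so $\mathcal G$ is of class $C^2$ by Lemma~\ref{lem:deform}. Expanding \eqref{eq:push} for smooth $u$ identifies the Taylor coefficients of the density:
\begin{align*}
\rho_{X_{s,t}}=\rho-\partial_k(s\rho+tY)+\tfrac12\partial_k^2\big(s^2\rho+2stY+t^2Y^2/\rho\big)+o(s^2+t^2)\qquad\text{in }C^1(\T).
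\end{align*}
The first term of $\mathcal G$ does not depend on $s$. By \eqref{eq:fine} and \eqref{eq:algebra}, its first two $t$-derivatives at the origin are bounded by $C\norm Y_*$ and $C\norm Y_*^2$. The condition $\partial_t\mathcal G(0,0)=0$ therefore gives
\begin{align}
|\inner{v,\partial_kY}|\le C\norm Y_*.\label{eq:first}
\end{align}
The second derivatives at the origin satisfy
\begin{align*}
\partial_s^2\mathcal G=m(\rho),\qquad\partial_s\partial_t\mathcal G=m(Y),\qquad\partial_t^2\mathcal G\le m(Y^2/\rho)+C\norm Y_*^2 .
\end{align*}
Since the Hessian is positive semidefinite, we conclude that $m(\rho)\geq0$ and
\begin{align}
m(Y)^2\le m(\rho)\big(m(Y^2/\rho)+C\norm Y_*^2\big).\label{eq:bogoliubov}
\end{align}

\emph{Step 3: closing the estimate.} Let $\delta>0$ be so small that $\delta(\norm\rho_{C^3}+\norm{1/\rho}_{C^3})\le1$. Then $\norm\rho_{(\delta)}+\norm{1/\rho}_{(\delta)}\le C$. The number
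\begin{align*}
M\coloneqq\sup\big\{|m(Y)|:Y\in C^\infty(\T),\ \norm Y_{(\delta)}\le1\big\}
\end{align*}
is finite because $v$ is continuous on $C^1(\T)$. This is the only reason for introducing $\delta$. We have $m(\rho)\le CM$, and \eqref{eq:algebra} gives $\norm{Y^2/\rho}_{(\delta)}\le C\norm Y_\infty\norm Y_{(\delta)}$. Hence \eqref{eq:bogoliubov} implies
\begin{align}
m(Y)^2\le CM\big(M\norm Y_\infty\norm Y_{(\delta)}+\norm Y_{(\delta)}^2\big).\label{eq:tame}
\end{align}
The term of order $M^2$ carries the factor $\norm Y_\infty$, which is small for rapidly oscillating $Y$.

Let $\norm Y_{(\delta)}\le1$ and $0<r<1$, and write $Y=Y*\varphi_r+Y'$. We apply \eqref{eq:first} to $\partial_k(Y*\varphi_r)$ and obtain $|m(Y*\varphi_r)|\le C/r$ from \eqref{eq:mollify}. Again by \eqref{eq:mollify}, $\norm{Y'}_{(\delta)}\le2$ and $\norm{Y'}_\infty\le r$. So \eqref{eq:tame} gives $|m(Y')|\le C\sqrt r\,M+C\sqrt M$. Taking the supremum over $Y$, we find
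\begin{align*}
M\le C/r+C\sqrt r\,M+C\sqrt M .
\end{align*}
We choose $r$ with $C\sqrt r\le1/2$ and conclude that $M\le C$, independently of $\delta$ and $L$. Letting $\delta\to0$ for fixed $Y$ shows that $|\inner{v,\partial_k^2Y}|\le C\norm Y_*$. As $k$ was arbitrary, Lemma~\ref{lem:endpoint} yields $v\in\cV_0$ and $\norm v_{3/2}\le C$.

\emph{Step 4: conclusion.} Now let $\rho\in\cD$ be arbitrary. We apply the previous steps to $\rho*\varphi_r$ and obtain potentials that are bounded by $C$ in $\mL^{3/2}$. Let $v_L\in\cV_0$ be a weak limit point as $r\to0$. It satisfies \eqref{eq:uniform}. Since $\rho*\varphi_r\to\rho$ uniformly and $F_L$ is lower semicontinuous, \eqref{eq:subgradient} passes to the limit:
\begin{align}
F_L(\sigma)+\int v_L\sigma\ge F_L(\rho)+\int v_L\rho\qquad\text{for all }\sigma\in C^1(\T)\text{ with }\int\sigma=\nu.\label{eq:sub2}
\end{align}
Let $\Gamma'$ be any state and take $\sigma=\rho_{\Gamma'}*\varphi_r$. Then $F_L(\sigma)\le\cF(\Gamma')$ by Lemma~\ref{lem:bounds}\ref{it:convex}, and \eqref{eq:sub2} gives
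\begin{align}
\cF(\Gamma')+\int(v_L*\varphi_r)\,\rho_{\Gamma'}\ge F_L(\rho)+\int v_L\rho\qquad\text{for all }r>0.\label{eq:sub3}
\end{align}
Because $\rho_{\Gamma'}\in\mL^3$, we can let $r\to0$ and obtain $e_L(v_L)=F_L(\rho)+\int v_L\rho$. Thus every minimizer for $F_L(\rho)$ is an equilibrium state of $H_L(v_L)$.
\end{proof}

\section{The infinite crystal and its Kohn--Sham system}\label{sec:infinite}

Fix a thermodynamic sequence. The limit $e$ is concave, non-decreasing and invariant under translations of $v$, and $e(v+c)=e(v)+c\nu$ for constants $c$. By Lemma~\ref{lem:bounds}\ref{it:lip} it is continuous on $\cV$. Hence it is weakly upper semicontinuous, and at every $v\in\cV$ it has a supergradient, that is, a function $\sigma\in\mL^3$ with
\begin{align*}
e(u)\le e(v)+\int(u-v)\sigma\qquad\text{for all }u\in\cV.
\end{align*}
This inequality says exactly that $v$ attains the supremum defining $f(\sigma)$. By the properties just listed, it forces $\sigma\geq0$ and $\int\sigma=\nu$.

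\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
\ref{it:exist} We abbreviate $v_n=v_{L_n}$, $F_n=F_{L_n}$ and $e_n=e_{L_n}$. From $F_n(\rho)\ge e_n(u)-\int u\rho$ for all $u\in\cV$ we get
\begin{align}
\liminf_{n\to\infty}F_n(\rho)\ge f(\rho).\label{eq:liminf}
\end{align}
By \eqref{eq:uniform}, every subsequence has a further subsequence along which $v_n\rightharpoonup v$ for some $v\in\cV_0$. Choose states $\Gamma_n'$ with $\cF(\Gamma_n')+\int v\rho_{\Gamma_n'}\le e_n(v)+1/n$. By Lemma~\ref{lem:bounds}, $\norm{\rho_{\Gamma_n'}}_3\le C(v)$. Hence \eqref{eq:sub3} gives
\begin{align*}
F_n(\rho)+\int v_n\rho\le e_n(v)+\frac1n+C(v)\norm{v_n*\varphi_r-v}_{3/2}.
\end{align*}
Convolution with $\varphi_r$ is a compact operator on $\mL^{3/2}(\T)$. Letting first $n\to\infty$ along the subsequence and then $r\to0$, we obtain
\begin{align*}
\limsup F_n(\rho)\le e(v)-\int v\rho\le f(\rho).
\end{align*}
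Together with \eqref{eq:liminf}, this shows that $F_n(\rho)\to f(\rho)$ along the whole sequence, and that every weak limit point of $(v_n)$ attains the supremum in \eqref{eq:f}.

Conversely, let $v\in\cV_0$ be any maximizer in \eqref{eq:f}. Then $F_n(\rho)+\int v\rho-e_n(v)\to0$. Taking minimizers for $F_n(\rho)$ in Definition~\ref{def:eq}, we see that $\rho$ is an equilibrium density of $v$. By Theorem~\ref{thm:HK}\ref{it:a}, at most one element of $\cV_0$ has this property. So the maximizer is unique. We call it $v[\rho]$, and the whole sequence $(v_n)$ converges weakly to it.

\ref{it:diff} By \eqref{eq:uniform} and \ref{it:exist}, the potentials $v[\rho_j]$ are bounded in $\mL^{3/2}$. Suppose that they converge weakly to $v$ along a subsequence. Since $e$ is weakly upper semicontinuous and $f$ is lower semicontinuous on $\mL^3$, we have along this subsequence
\begin{align*}
e(v)-\int v\rho\ge\limsup_j\Big(e(v[\rho_j])-\int v[\rho_j]\rho_j\Big)=\limsup_jf(\rho_j)\ge f(\rho).
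\end{align*}
Hence $v=v[\rho]$, which proves the continuity. For small $|t|$, the densities $\rho+t\sigma$ lie in $\cD$ and $b(\rho+t\sigma)$ is bounded. By \eqref{eq:f},
\begin{align*}
-t\int v[\rho]\,\sigma\le f(\rho+t\sigma)-f(\rho)\le-t\int v[\rho+t\sigma]\,\sigma .
\end{align*}
The formula for the derivative follows from the continuity.

\ref{it:var} The inequality $e(v)\le f(\rho)+\int v\rho$ holds by definition. For the converse, let $\sigma$ be a supergradient of $e$ at $v$, so that $e(v)=f(\sigma)+\int v\sigma$. Concavity and translation invariance give $e(u)\le e(u*\varphi_r)$ for all $u\in\cV$, and therefore $f(\sigma*\varphi_r)\le f(\sigma)$. For $0<r<1$, the density $\rho_r=(1-r)\,\sigma*\varphi_r+r\nu$ belongs to $\cD$. By convexity,
\begin{align*}
f(\rho_r)+\int v\rho_r\le(1-r)f(\sigma)+rf(\nu)+\int v\rho_r .
\end{align*}
Since $f(\nu)<\infty$ and $\rho_r\to\sigma$ in $\mL^3$, the right-hand side tends to $e(v)$ as $r\to0$.
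\end{proof}

For the last theorem we need the absence of flat bands. We quote it from \cite{She01}, where it is proved for potentials in $\mL^{d/2}_{\rm loc}$ in any dimension $d\geq3$.

\begin{lemma}[Shen]\label{lem:shen}
For every $v\in\cV$, the spectrum of $-\Delta+v$ on $\mL^2(\R^3)$ is purely absolutely continuous.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Let $\lambda=\theta=0$ and $v\in\cV$. For $p\in B\coloneqq[-\pi,\pi)^3$, let $\varepsilon_1(p)\le\varepsilon_2(p)\le\dots$ be the eigenvalues of $h_p=(-\mathrm i\nabla+p)^2+v$ on $\mL^2(\T)$. They are continuous in $p$ and tend to infinity uniformly in $p$. The eigenvalues of $-\Delta+v$ on $\mL^2(\Lambda_L;\C^q)$ are the $\varepsilon_j(p)$ with $p\in B\cap(2\pi/L)\Z^3$, each repeated $q$ times. As $L^3e_L(v)$ is the sum of the lowest $N$ of them,
\begin{align*}
e_L(v)=\max_{\mu\in\R}\Big\{\mu\nu-\frac q{L^3}\sum_{p\in B\cap(2\pi/L)\Z^3}\sum_j\big(\mu-\varepsilon_j(p)\big)_+\Big\}.
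\end{align*}
The maximum is attained between $\inf\varepsilon_1$ and $\sup\varepsilon_\nu$, and the Riemann sums converge locally uniformly in $\mu$. Thus every sequence $L_n\to\infty$ is thermodynamic, with
\begin{align}
e(v)=\max_{\mu\in\R}\big\{\mu\nu-\Omega(v,\mu)\big\},\qquad\Omega(v,\mu)\coloneqq\frac q{(2\pi)^3}\int_B\sum_j\big(\mu-\varepsilon_j(p)\big)_+\dd p.\label{eq:bloch}
\end{align}

Fix $\mu\in\R$. By Lemma~\ref{lem:shen}, $\mu$ is not an eigenvalue of $-\Delta+v$ on $\mL^2(\R^3)$. Hence, for almost every $p$, it is not an eigenvalue of $h_p$. Let
\begin{align*}
\rho_{v,\mu}(x)\coloneqq q\,\mathbf 1_{(-\infty,\mu]}(-\Delta+v)(x,x)=\frac q{(2\pi)^3}\int_B\mathbf 1_{(-\infty,\mu]}(h_p)(x,x)\dd p .
\end{align*}
First-order perturbation theory for $h_p$ and dominated convergence show that, for real $\phi\in\mL^\infty(\T)$,
\begin{align*}
\Omega(v+t\phi,\mu)=\Omega(v,\mu)-t\int\phi\,\rho_{v,\mu}+o(t).
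\end{align*}
The choice $\phi=-1$ gives $\partial_\mu\Omega=\int\rho_{v,\mu}$. Since $\Omega$ is convex in $\mu$, the maximizers in \eqref{eq:bloch} are exactly the $\mu$ with $\int\rho_{v,\mu}=\nu$. For such $\mu$ and any supergradient $\sigma$ of $e$ at $v$, we get
\begin{align*}
e(v)+t\int\phi\,\sigma\ge e(v+t\phi)\ge\mu\nu-\Omega(v+t\phi,\mu)=e(v)+t\int\phi\,\rho_{v,\mu}+o(t).
\end{align*}
As $t$ can have either sign, $\sigma=\rho_{v,\mu}$. So the density of the Fermi sea with $\nu$ electrons per cell is the one and only supergradient of $e$ at $v$.

Consequently, $\rho\in\cD$ equals $\rho_{v,\mu}$ for some $\mu$ if and only if $v$ attains the supremum in \eqref{eq:f}. By the proof of Theorem~\ref{thm:infinite}\ref{it:exist}, $v[\rho]$ is the only element of $\cV_0$ that does so.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the density-to-potential map of an infinite three-dimensional Coulomb crystal is well defined on $\cD$, takes values in $\mL^{3/2}$, and is minus the derivative of the universal functional per cell. This holds at every temperature and coupling strength. We close with three points that our results do not settle.
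\begin{enumerate}[label=(\roman*)]
\item Membership in $\cD$ is a sufficient condition for representability. We have not shown that the equilibrium densities of a given interacting crystal belong to $\cD$. That would be the analogue of the positivity theorem of \cite{Cor25a}, and it would require pointwise bounds on the density that are uniform in the volume. The variational principle in Theorem~\ref{thm:infinite}\ref{it:var} and the uniqueness in Theorem~\ref{thm:HK}\ref{it:b} do not depend on this question, but the Kohn--Sham equations for a particular material do.
\item Except for $\lambda=\theta=0$, we have not proved that the free energy is independent of the thermodynamic sequence. Whenever it is, Theorem~\ref{thm:infinite} shows that the potentials $v_L$ converge weakly as $L\to\infty$, without passing to a subsequence.
\item All our potentials are periodic. Defects and disorder are not covered, and neither are macroscopic electric fields, for which the periodic density alone is not expected to determine the potential \cite{GGG95}.
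\end{enumerate}

\end{document}
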